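\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Self-diffusion in Stokes suspensions]{Self-diffusion of closely spaced rigid particles in three-dimensional Stokes flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

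\begin{abstract}
We consider infinitely many rigid convex particles in Brownian motion in a three-dimensional Stokes fluid, with the exact many-body hydrodynamic interaction. Stress concentration in the narrow regions between the particles makes the mobility degenerate. At every activity of the hard-core Gibbs measure we construct the equilibrium dynamics, and we prove that no two particles ever touch and that a tagged particle converges, under diffusive scaling, to a nondegenerate Brownian motion. Thus the singular forces prevent all collisions but never arrest the suspension. For spheres at small volume fraction $\phi$, we prove Batchelor's formula $D_0(1-\alpha\phi+o(\phi))$ for the long-time self-diffusion coefficient, where $\alpha$ is given by the two-sphere problem.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the thermal motion of infinitely many rigid particles in a viscous fluid which fills $\R^3$. Fix a convex body $K$ with $C^2$ boundary and positive principal curvatures, normalized by $\overline B_1\subset K\subset\overline B_{R_0}$. A \emph{particle} $a_i=(x_i,Q_i)\in\R^3\times SO(3)$ has center $x_i$ and occupies $K_i=x_i+Q_iK$. A \emph{packing} is a set of particles with disjoint interiors. When forces $F_i$ and torques $T_i$ act on the particles, the fluid obeys
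\begin{equation}\label{stokes}
\begin{cases}
\mu\Delta u=\nabla p,\quad\nabla\cdot u=0&\text{in }\R^3\setminus\bigcup_iK_i,\\
u=v_i+\omega_i\times(x-x_i)&\text{in }K_i,\\
\int_{\partial K_i}\sigma\nu=-F_i,\quad\int_{\partial K_i}(x-x_i)\times\sigma\nu=-T_i,\\
u\to0&\text{at infinity},
\end{cases}
\end{equation}
where $\sigma=2\mu e(u)-p\mathbb I$ is the stress, $e(u)$ is the strain, and $\nu$ points out of $K_i$. The linear map $M:(F_i,T_i)_i\mapsto(v_i,\omega_i)_i$ is the \emph{mobility}. If the thermal energy is normalized to one, the particles diffuse with the Smoluchowski generator $\nabla\cdot M\nabla$. This is the standard model of a colloidal suspension \cite{Ba76,EM}.

Much is known about \eqref{stokes} when two particles are at a small distance $\varepsilon$. The blow-up of the stress was determined by Ammari, Kang, Kim and Yu \cite{AKKY} for disks and by Li and Xu \cite{LX} for convex inclusions. Dong, Li, Teng and Zhang \cite{DLTZ1,DLTZ2} estimated its higher derivatives. In three dimensions, moving the two particles toward each other at unit speed creates a velocity gradient of order $\varepsilon^{-3/2}$ and requires a force of order $\varepsilon^{-1}$. This force is what keeps a falling ball from reaching a wall \cite{HT}. In a suspension at equilibrium the law of the gaps has a positive density at zero, so the resistance $\varepsilon^{-1}$ has infinite mean. We ask what this stress concentration does to the motion of the suspension as a whole.

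For a frozen random configuration, Duerinckx and Gloria \cite{DG1} defined the effective viscosity without separating the particles, and they recently studied Batchelor's formula for sedimentation \cite{DG2}. The rigorous theory of infinitely many \emph{moving} Brownian particles has, as far as we know, always omitted the fluid and replaced $M$ by the identity. For that model the dynamics was constructed in \cite{Os96,Ta}, and the invariance principle for a tagged particle rests on \cite{KV,DFGW}. The result closest to ours is due to Osada \cite{Os98}, who proved that the self-diffusion matrix of reflecting Brownian balls is positive at every activity. With the true mobility, which is degenerate and depends on all the particles, there are formal theories. Batchelor \cite{Ba76,Ba83} computed the first correction to the self-diffusion coefficient of a dilute suspension. Approximate theories of dense suspensions predict that this coefficient vanishes well below close packing \cite{BGS,TO}.

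We now fix the notation. For a packing $X$, put
\[
h_{ij}=\dist(K_i,K_j),\qquad h_i=\min\big(1,\min_{j\ne i}h_{ij}\big).
\]
Let $\cA(X)$ be the space of compactly supported divergence-free $u\in H^1(\R^3;\R^3)$ which are rigid on each particle. We write $V_i=(v_i,\omega_i)$ for the velocities of $u$, and $\|u\|^2=2\mu\int|e(u)|^2=\mu\int|\nabla u|^2$. For a function $F$ of the packing, $\nabla_iF\in\R^6$ is its gradient under translations and rotations of $K_i$, and $\partial_uF=\sum_iV_i\cdot\nabla_iF$. When finitely many $\nabla_iF$ are nonzero, set
\begin{equation}\label{Gamma}
\Gamma(F)=\sup_{u\in\cA(X)}\big(2\partial_uF-\|u\|^2\big).
\end{equation}
For finite $X$, \eqref{stokes} is the Euler--Lagrange system of \eqref{Gamma}, and $\Gamma(F)=\nabla F\cdot M\nabla F$. For infinite $X$, \eqref{Gamma} defines $M$ as the limit of the mobilities in large containers with no-slip walls.

Let $da$ be the product of Lebesgue measure and the Haar probability measure. Let $Y_A$ denote the particles of $Y$ with centers in $A$, and write $S\sim Y$ if $S$ and $Y$ together form a packing. A law $\PP$ on packings is a \emph{Gibbs measure of activity} $z>0$ if, for all bounded $A\subset\R^3$ and all $H\ge0$,
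\begin{equation}\label{DLR}
\E H(Y)=\sum_{n\ge0}\frac{z^n}{n!}\int_{(A\times SO(3))^n}\E\big[H(Y\cup S)\one_{\{Y_A=\emptyset,\ S\sim Y\}}\big]\,dS .
\end{equation}
Throughout, $\PP$ is a Gibbs measure which is stationary and ergodic under translations. Such measures exist for every $z$ \cite{De}. For balls, their volume fractions approach close packing as $z\to\infty$ \cite{MM}.

A state is a pair $(a_0,Y)$ with $a_0\sim Y$, where $a_0$ is the tagged particle. We identify states which differ by a translation in $\Z^3$. With the vague topology on $Y-x_0$, the states form a compact space $\mathcal S$. Let $m$ be the probability measure on $\mathcal S$ proportional to $\one_{\{a_0\sim Y\}}da_0\,\PP(dY)$. Let $\cC$ be the algebra of continuous functions on $\mathcal S$ which depend only on the particles within a bounded distance of $x_0$, and which are $C^1$ with bounded gradient wherever these particles do not touch. The Dirichlet form of $\nabla\cdot M\nabla$ is
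\[
\cE(f)=\int\Gamma(f)\,dm,\qquad f\in\cC .
\]
The gradient of $\xi\cdot x_0$ is well defined on $\mathcal S$, and we define the symmetric matrix $D$ by
\begin{equation}\label{D}
\xi\cdot D\xi=\inf_{f\in\cC}\cE(\xi\cdot x_0+f),\qquad\xi\in\R^3 .
\end{equation}
By averaging, $f$ may be restricted to the class $\cC_0$ of translation invariant elements of $\cC$. Constants $c,C>0$ may change from line to line. They depend on $K$ and $\mu$, and on further parameters only where we say so. We write $\jb x=1+|x|$.

\subsection{Diffusion at every concentration}
The narrow regions enter through the following estimates. They hold for any number of particles.

\begin{prop}\label{neck}
Let $X$ be a packing with positive gaps.

\textup{(i)} If $u\in\cA(X)$, then $|V_i|\le C\|u\|$ and $|\partial_uh_{ij}|\le Ch_{ij}^{1/2}\|u\|$.

\textup{(ii)} Given $i$ and $V\in\R^6$, there is $u\in\cA(X)$, supported within distance $1$ of $K_i$, such that $V_i=V$, $V_j=0$ for $j\ne i$, and $\|u\|^2\le C|V|^2/h_i$.

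Consequently,
\begin{equation}\label{two}
\Gamma(h_{ij})\le Ch_{ij},\qquad c\sum_ih_i|\nabla_iF|^2\le\Gamma(F)\le C\Big(\sum_i|\nabla_iF|\Big)^2 .
\end{equation}
\end{prop}

Our first theorem has no restriction on the concentration or on the phase.

\begin{theorem}\label{main1}
Let $z>0$, and let $\PP$ be a stationary ergodic Gibbs measure of activity $z$.

\textup{(i)} The form $(\cE,\cC)$ is closable in $L^2(m)$. Its closure is the Dirichlet form of an $m$-reversible diffusion $Z_t$ on $\mathcal S$ with infinite lifetime.

\textup{(ii)} Start $Z_t$ from $m$. Almost surely, no two particles touch at any time.

\textup{(iii)} Let $x_0(t)\in\R^3$ be the continuous trajectory of the tagged center. As $\varepsilon\to0$, the process $\varepsilon(x_0(t/\varepsilon^2)-x_0(0))$ converges in law, locally uniformly in $t$, to a Brownian motion with covariance $2Dt$. Moreover,
\[
D\ge c\,\mathbb I,\qquad\text{with }c>0\text{ depending only on }K,\ \mu\text{ and }z .
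\]
\end{theorem}

The main point is the lower bound for $D$. At high density almost every particle is caged, and the mobility gives no uniform control of the direction that opens a narrow gap. We let the tagged particle carry a cavity with it. The cavity is made by a radial map of slow power growth, which is close enough to a dilation to separate convex bodies of any orientation. Far from the cavity we switch the map off, one cluster of close particles at a time. The map is arranged so that $|V_i|^2\le Ch_i$ away from its center, which exactly compensates for the singular resistance. A percolation argument leads the cavity around the rare large clusters.

\subsection{Batchelor's formula}
Let $K=\overline B_1$, and let $D_0=1/(6\pi\mu)$ be the Stokes--Einstein coefficient. For $|x|>2$, let $\Gamma_x(F_0,F_1)$ be the quadratic form of the mobility of two torque-free spheres, centered at $0$ and $x$, under forces $F_0$ and $F_1$. For a unit vector $\xi$, set
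\begin{equation}\label{beta}
\beta=\sup_{\chi\in C_c^\infty(\R^3)}\int_{|x|>2}\Big(D_0-\Gamma_x\big(\xi-\nabla\chi(x),\nabla\chi(x)\big)\Big)dx,\qquad\alpha=\frac{3\beta}{4\pi D_0}.
\end{equation}
These numbers do not depend on $\xi$.

\begin{theorem}\label{main2}
For spheres we have $0<\alpha<\infty$. If $\phi$ is the volume fraction, then as $z\to0$,
\[
D=D_0(1-\alpha\phi)\,\mathbb I+o(\phi).
\]
\end{theorem}

The Euler--Lagrange equation of \eqref{beta} is the two-sphere Smoluchowski equation used by Batchelor. Its numerical solution gives $\alpha\approx2.10$ \cite{Ba83,CF}; we do not recompute this value.

The difficulty here is the long range of the flow. The field of the tagged sphere decays like $|x|^{-1}$, and cutting it off at distance $L$ costs an energy of order $1/L$. We must therefore let it carry all the spheres in a ball of radius $L\gg1/\phi$. That ball contains many close pairs and triples, which the field would push into each other. We construct an auxiliary flow which moves close spheres together and preserves the equilibrium measure exactly on isolated spheres and pairs. The remaining error is controlled by a Hardy inequality for the removal of one sphere to infinity.

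\begin{remark}
Theorem \ref{main1} concerns equilibrium states and infinite time. Its constant is extremely small for large $z$, so it does not contradict the arrest seen on experimental time scales or in metastable states. We work with the minimal closed extension of $\cE$, as in \cite{Os96}, and we do not prove uniqueness of the dynamics.
\end{remark}

Section \ref{sec2} proves Proposition \ref{neck} and constructs the dynamics. Section \ref{sec3} treats arbitrary activities. Sections \ref{sec4} and \ref{sec5} contain the estimates for dilute suspensions. The theorems are proved in Section \ref{sec6}, and the Appendix contains the invariance principle.

\section{Preliminary results}\label{sec2}

\subsection{Estimates in the narrow regions}
The two exponents in Proposition \ref{neck} are those of classical lubrication theory. The flux argument and the use of a vector potential below follow the ideas of \cite{St,HT}.

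\begin{proof}[Proof of Proposition \ref{neck}]
(i) The first bound follows from Sobolev's inequality. It implies the second unless $h=h_{ij}$ is small. In that case choose coordinates in which the nearest points of $K_i$ and $K_j$ are $(0',\pm h/2)$. For a suitable $C_1$, the cylinder $Z=\{|x'|<\sqrt h,\ |x_3|<C_1h\}$ has its top in $K_i$ and its bottom in $K_j$. Let $w$ be $u$ minus the rigid motion of $K_j$. Then $w$ is divergence free and vanishes on the bottom. On the top, $w_3$ is affine and equals $\partial_uh$ at the center. Hence
\[
\pi r^2|\partial_uh|\le\int_{Z\cap\{|x'|=r\}}|w|\qquad\text{for a.e. }r<\sqrt h .
\]
Integrate in $r$, and use Poincar\'e's inequality in $x_3$ and $|Z|\le Ch^2$. This gives $h^{3/2}|\partial_uh|\le Ch^2\|\nabla w\|_{L^2(Z)}\le Ch^2\|u\|$.

(ii) Choose $r_1\le1$ and $R_1$ such that, at each boundary point, $K$ contains a tangent ball of radius $r_1$ and lies in a tangent ball of radius $R_1$. For each $j$ with $h_{ij}\le r_1$, let $p_j\in\partial K_i$ be the point nearest to $K_j$, and let $P$ be the set of these points. The balls of radius $r_1$ centered at $p_j+(h_{ij}+r_1)\nu(p_j)$ lie in different particles. Hence $|p_j-p_k|\ge c$ for $j\neq k$, and $\#P\le C$. Put
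\[
d(x)=\dist(x,K_i),\qquad\delta(x)=h_i+\prod_{p\in P}|x-p|^2 .
\]
On $\{d\le1\}$ the product is comparable to $\min(1,\dist(x,P)^2)$. If $h_{ij}\le r_1$, then $K_j$ lies beyond the tangent plane at $p_j$, so $d(x)\ge(R_1^2+|x-p_j|^2)^{1/2}-R_1$ on $K_j$. Also $d\ge h_{ij}\ge h_i$ on every $K_j$. Thus there is $c_1>0$ such that, within $\{d\le1\}$, we have $c_1\delta\le1/2$, and $d\ge c_1\delta$ on all the other particles.

Let $\vartheta$ be smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put $\chi=\vartheta(d/(c_1\delta))$ on $\{d\le1\}$ and $\chi=0$ elsewhere. For $k=1,2$, the derivative $\nabla^k\chi$ vanishes outside $N=\{0<d<\min(1,c_1\delta)\}$ and is bounded by $C\delta^{-k}$. Let $A$ be a vector potential of the prescribed rigid motion, with $C^2$ norm at most $C|V|$ on $\{d\le1\}$. By subtracting the gradient of a function supported near $P$, we arrange that $A=0$ on $P$. Then $|A|\le C|V|\delta^{1/2}$. The field $u=\curl(\chi A)$ has the required velocities, and $|\nabla u|\le C|V|\delta^{-3/2}$ on $N$. Since $|N\cap\{\delta\le s\}|\le Cs^2$ and $\delta\ge h_i$, a dyadic sum gives $\int_N\delta^{-3}\le C/h_i$.

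The upper bounds in \eqref{two} follow from (i). For the lower bound, insert in \eqref{Gamma} the sum of the fields from (ii) with $V_i=ch_i\nabla_iF$. Their supports have bounded overlap.
\end{proof}

\subsection{Gibbs measures}
We use two standard consequences of \eqref{DLR}; see \cite{De}. If the sum runs over ordered $n$-tuples of distinct particles, then
\begin{gather}
\E\sum_{S\subset Y}H(S,Y\setminus S)=z^n\int\E\big[H(S,Y)\one_{\{S\sim Y\}}\big]dS,\label{GNZ}\\
\E H(Y\setminus Y_A)\le e^{z|A|}\,\E\big[H(Y)\one_{\{Y_A=\emptyset\}}\big].\label{del}
\end{gather}
In particular $\PP(Y_A=\emptyset)\ge e^{-z|A|}$, and all gaps are almost surely positive.

Fix $R$, the packing $Y\setminus Y_{B_R}$, and the number $n$ of particles in $Y_{B_R}$. The corresponding \emph{fibre} is the open set of $(a_0,\dots,a_n)\in(B_R\times SO(3))^{n+1}$ for which all gaps are positive. By \eqref{DLR}, the restriction of $\one_{\{a_0\sim Y\}}da_0\,\PP(dY)$ to $\{x_0\in B_R\}$ is a mixture of the measures $da_0\cdots da_n$ on the fibres.

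\subsection{The equilibrium dynamics}

\begin{prop}\label{closable}
The form $(\cE,\cC)$ is closable. Its closure $(\cE,\cF)$ is a regular local Dirichlet form on the support of $m$, with $\cE(1)=0$. If $f\in\cF$ and $\cE(f)=0$, then $f$ is a.e.\ constant on each connected component of almost every fibre.
\end{prop}

\begin{proof}
Represent states with $x_0\in[0,1)^3$, and let $R>2$. Define $\Gamma_R$ as in \eqref{Gamma}, using only fields supported in $\overline B_{R+R_0+1}$ with $V_i=0$ for $|x_i|\ge R$. Then $\Gamma_R\uparrow\Gamma$. Weak limits of admissible fields are admissible, so $\Gamma_R$ is upper semicontinuous in the packing as long as no center lies on $\partial B_R$. Thus $\Gamma_R$ and $\Gamma$ are measurable. By Proposition \ref{neck}, on each fibre $\Gamma_R$ is a quadratic form in $(\nabla_0f,\dots,\nabla_nf)$ with bounded and locally uniformly elliptic coefficients.

Suppose $f_k,f\in\cC$ and $f_k\to f$ in $L^2(m)$. Along a subsequence which attains $\liminf\cE(f_k)$, the convergence holds in $L^2$ of almost every fibre. Weak compactness in $H^1_{\rm loc}$ of the fibre and Fatou's lemma give $\int\Gamma_R(f)\,dm\le\liminf\cE(f_k)$. Letting $R\to\infty$, we see that $\cE$ is lower semicontinuous on $\cC$, and hence closable. The algebra $\cC$ is dense in $C(\mathcal S)$ by the Stone--Weierstrass theorem. The chain rule gives the Markov property and locality, which pass to the closure \cite[Section 3.1]{FOT}.

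Finally, suppose $f_k\to f$ in $L^2(m)$ and $\cE(f_k)\to0$. By \eqref{two}, along a subsequence $\nabla f_k\to0$ in $L^2_{\rm loc}$ of almost every fibre. This proves the last assertion.
\end{proof}

Every regular local Dirichlet form has an associated diffusion \cite[Section 7.2]{FOT}. Since $\cE(1)=0$, the diffusion $Z_t$ associated with $(\cE,\cF)$ has infinite lifetime. The next statement is a version of the theorems of \cite{KV,DFGW}. We prove it in the Appendix.

\begin{prop}\label{clt}
Suppose that every bounded translation invariant $f\in\cF$ with $\cE(f)=0$ is constant. Then $\varepsilon(x_0(t/\varepsilon^2)-x_0(0))$ converges in law to a Brownian motion with covariance $2Dt$.
\end{prop}

\section{Estimates for a moving cavity}\label{sec3}

In this section $z$ is arbitrary, and constants may depend on it. Deformations adapted to clusters of nearly touching particles were used by Richthammer \cite{Ri} for hard disks, and subcritical clusters are also central in \cite{DG1}.

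\subsection{An expanding map}
Put $\kappa=1/(4R_0)$, $\Lambda=(2R_0+1)/\kappa$, and
\[
b(x)=\Lambda\max(|x|,\kappa)^{1-\kappa}\frac x{|x|},\qquad x\ne0 .
\]
Then $|b|\ge2R_0+1$ and $|\nabla b|\le C(1+|x|^{-1})$.

\begin{lemma}\label{sep}
Let $h_{ij}>0$, and let $n$ be the direction of the shortest segment from $K_j$ to $K_i$. After translating $K_i$ by $t_i$ and $K_j$ by $t_j$, the gap is at least $h_{ij}+n\cdot(t_i-t_j)$. Moreover $n\cdot(x_i-x_j)\ge|x_i-x_j|/R_0$, and if $0<|x_j|\le|x_i|$, then
\[
n\cdot(b(x_i)-b(x_j))\ge\Lambda|x_i|^{-\kappa}/R_0 .
\]
\end{lemma}

\begin{proof}
The bodies lie on opposite sides of a slab with normal $n$ and width $h_{ij}$. This gives the first claim. It also gives $n\cdot(x_i-x_j)\ge h_{ij}+2$, while $|x_i-x_j|\le h_{ij}+2R_0$. For the last claim, note that $|x_i|\ge1$ and write $b(x_j)=\Lambda|x_i|^{-\kappa}(x_j+w)$. By the arithmetic--geometric mean inequality,
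\[
|w|=|x_i|^\kappa\max(|x_j|,\kappa)^{1-\kappa}-|x_j|\le\kappa(|x_i|-|x_j|)+\kappa\le2\kappa|x_i-x_j| .
\]
Thus $n\cdot(x_i-x_j-w)\ge|x_i-x_j|/(2R_0)\ge1/R_0$.
\end{proof}

The particles which do not overlap a given particle but are within distance $\rho\le1$ of it have measure at most $C\rho$. Fix $\rho$ with $Cz\rho\le e^{-1}$. A \emph{chain} is a sequence of distinct particles whose consecutive gaps are less than $\rho$. A \emph{cluster} is a maximal set connected by chains. By \eqref{GNZ}, the expected number of chains of $k$ particles whose first center is in $A$ is at most $z|A|e^{1-k}$. So all clusters are finite. The \emph{leader} of a cluster is its lexicographically first particle, and $x_i^*$ denotes the center of the leader of the cluster of $a_i$.

Let $r$ be large and $\ell=\lceil r^{\kappa/2}\rceil$. Call $y\in\R^3$ \emph{good} if no chain of $\ell$ particles starts in $B_{2r}(y)$. Fix a radial $\zeta\in C_c^\infty(B_1)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{1/2}$. Like every nonnegative function in $C_c^2$, it satisfies $|\nabla\zeta|^2\le C\zeta$. For $0\le s\le1$, define $T_y^sY$ by keeping all orientations and moving the centers according to
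\begin{equation}\label{T}
x_i\mapsto x_i+s\,\zeta_i\,b(x_i-y),\qquad\zeta_i=\zeta\big((x_i^*-y)/r\big).
\end{equation}
We write $T_y=T_y^1$.

\begin{lemma}\label{cavity}
Let $r$ be sufficiently large, and let $y$ be a good point which is not a center.

\textup{(i)} Only particles with centers in $B_{2r}(y)$ move, and all gaps of $T_y^sY$ are positive. If a particle $(y,Q)$ is at positive distance from $Y$, it is at positive distance from $T^s_yY$.

\textup{(ii)} For every $Q$, the particle $a_0=(y,Q)$ and $T_yY$ form a packing in which $h_0=1$ and $h_i\ge c_r\zeta_i$.

Moreover, for every $y\in\R^3$ and $H\ge0$,
\begin{equation}\label{dens}
\E\big[\one_{\{y\text{ good}\}}H(T_yY)\big]\le C_r\,\E H(Y).
\end{equation}
\end{lemma}

\begin{proof}
Take $y=0$. A cluster with a center in $B_{2r}$ has diameter at most $C\ell$. Hence $|\zeta_i-\zeta(x_i/r)|\le C\ell/r$ for every $i$. Also $\zeta_i=0$ if $|x_i|\ge2r$, and $\zeta_i=1$ if $|x_i|\le r/4$. For $|x_j|\le|x_i|$, the relative displacement of the two particles is
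\[
s\zeta_i\big(b(x_i)-b(x_j)\big)+s(\zeta_i-\zeta_j)b(x_j).
\]
The last term vanishes if they belong to the same cluster or if $|x_j|\ge2r$. Otherwise $h_{ij}\ge\rho$, and this term has length at most $Cr^{-\kappa}(h_{ij}+\ell)\le h_{ij}/2$. By Lemma \ref{sep}, the new gap is at least $h_{ij}/2+c_rs\zeta_i$. For $s=1$ it is therefore at least $c_r\max(\zeta_i,\zeta_j)$, since either $\zeta_i=\zeta_j$ or $h_{ij}\ge\rho$. All centers move radially outward, so by Lemma \ref{sep} their gaps to a particle centered at $0$ do not decrease. For $s=1$ they end outside $B_{2R_0+1}$. This proves (i) and (ii).

The moving particles and their leaders start and end in $A=B_{3r}$. Apply \eqref{DLR} with this $A$, where only $n\le C_r$ contribute. Split the integral according to which particles move and which particle leads each of them. There are at most $C_r$ cases. In each case a leader is moved by $x\mapsto x+\zeta(x/r)b(x)$ and, given the leader, another particle is moved by $x\mapsto x+\zeta_ib(x)$. Both are radial maps $t\mapsto\varphi(t)$ with $\varphi(t)\ge t$ and $\varphi'\ge1-Cr^{-\kappa}\ge1/2$. The full map is thus injective and triangular, with Jacobian at least $2^{-n}$. Its values are packings compatible with the exterior. A change of variables and \eqref{DLR} give \eqref{dens}.
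\end{proof}

\subsection{Lower bound for the diffusion matrix}

\begin{prop}\label{pos}
There is $c=c(K,\mu,z)>0$ such that $D\ge c\,\mathbb I$.
\end{prop}

\begin{proof}
Let $|\xi|=1$, $f\in\cC_0$ and $F=\xi\cdot x_0+f$. For good $y$, put
\[
G(y)=\int_{SO(3)}F\big((y,Q),T_yY\big)\,dQ .
\]
Then $|G(y)-\xi\cdot y|\le\|f\|_\infty$.

\smallskip\noindent\textbf{Step 1. The gradient of $G$.}
The leaders do not depend on $y$. So when $y$ moves at unit speed, the image of $x_i$ under \eqref{T} moves at speed at most $C_r\zeta_i^{1/2}(1+|x_i-y|^{-1})$. By Lemma \ref{cavity}(ii), \eqref{two} and the Cauchy--Schwarz inequality,
\[
|\nabla G(y)|^2\le C_r\Big(1+\sum_{|x_i-y|<2r}|x_i-y|^{-2}\Big)\int_{SO(3)}\Gamma(F)\big((y,Q),T_yY\big)\,dQ .
\]
The first factor has finite expectation by \eqref{GNZ}. Since $\Gamma(F)$ is translation invariant, \eqref{dens} gives
\begin{equation}\label{gradG}
\E\big[\one_{\{y\text{ good}\}}|\nabla G(y)|\big]\le C_r\,\cE(F)^{1/2}.
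\end{equation}

\smallskip\noindent\textbf{Step 2. Disjoint crossings.}
We use the crossing argument of \cite{GK}. Take a unit vector $\xi'\perp\xi$ and the grid of sites $r(k_1\xi+k_2\xi')$, $0\le k_1,k_2\le N$. Call a site \emph{closed} if a chain of $\ell$ particles starts within distance $3r$ of it, and \emph{open} otherwise. Every point of an edge with an open endpoint is good. Chains belonging to closed sites more than $8r$ apart are disjoint, and any $k$ sites contain at least $k/300$ which are that far apart. By \eqref{GNZ}, the probability that $k$ given sites are closed is at most $\eta^{k/300}$, where $\eta=Cr^3e^{-\ell}$. Fix $r$ so large that $16\eta^{1/600}\le1/2$.

Consider self-avoiding paths from $\{k_2=0\}$ to $\{k_2=N\}$, with diagonal steps allowed. The probability that at least half of the sites of one such path are closed is at most $(N+1)\sum_{k>N}16^k\eta^{k/600}$. So for large $N$, with probability at least $1/2$, every such path contains at least $N/2$ open sites. A set of sites which meets every nearest-neighbor path from $\{k_1=0\}$ to $\{k_1=N\}$ contains a path of the preceding kind. By Menger's theorem there are then at least $N/2$ disjoint open nearest-neighbor paths from $\{k_1=0\}$ to $\{k_1=N\}$.

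Almost surely no center lies on the grid. Along each of these paths, $G$ is continuous and increases by at least $rN-2\|f\|_\infty$. We sum over the paths and apply \eqref{gradG} on all $2N(N+1)$ edges:
\[
\tfrac14N\,(rN-2\|f\|_\infty)\le2N(N+1)\,r\,C_r\,\cE(F)^{1/2}.
\]
Letting $N\to\infty$ gives $\cE(F)\ge c$.
\end{proof}

\subsection{Ergodicity}

\begin{prop}\label{erg}
If $f\in\cF$ is bounded and translation invariant and $\cE(f)=0$, then $f$ is constant.
\end{prop}

\begin{proof}
Fix $a=(y,Q)$ and $a'=(y',Q')$. Almost surely the segment $[y,y']$ contains no center, and it consists of good points for some arbitrarily large $r$. Suppose that $a$ and $a'$ are at positive distance from $Y$. Pass from $(a,Y)$ to $(a,T_yY)$ along $T_y^s$. Then move $y$ to $y'$, carrying the cavity, while turning $Q$ into $Q'$. Finally undo $T_{y'}$. By Lemma \ref{cavity}, finitely many particles move and no gap closes. Thus $(a,Y)$ and $(a',Y)$ lie in the same component of a fibre for all large $R$.

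By Proposition \ref{closable}, $f(a,Y)=f(a',Y)$ for almost every admissible $(a,a',Y)$. By \eqref{del} and ergodicity, the set of admissible $a$ almost surely has positive measure. So $f$ is a translation invariant function of $Y$ alone, and it is constant by ergodicity.
\end{proof}

\section{Estimates for the removal of a sphere}\label{sec4}

In this section and the next, $K=\overline B_1$ and $z$ is small. Constants do not depend on $z$. Under $m$ the orientations are independent and uniform, and $M$ does not depend on them. By averaging, we may take $f\in\cC_0$ in \eqref{D} to depend only on the centers. We identify spheres with their centers, place the tagged one at $0$, and write $X=Y\cup\{0\}$.

For bounded $A\supset B_2$, let $\PP_A$ be $\PP$ conditioned on $Y_A=\emptyset$. We abbreviate $\PP_{B_2}$ to $\PP_0$; this is the law of $Y$ under $m$. Norms $\|\cdot\|_p$ refer to $\PP_0$.

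A \emph{$t$-cluster} is a component of the graph which joins the centers of $X$ at distance less than $t$. Summing over spanning trees in \eqref{GNZ}, we obtain for every unit cube $Q$ and $n\ge1$
\begin{equation}\label{tree}
\E_0\,\#\{t\text{-clusters which meet }Q\text{ and contain exactly }n\text{ centers of }Y\}\le(C_tz)^n .
\end{equation}

\subsection{A Hardy inequality}
For $f\in\cC_0$, put
\[
\varrho(y)=\big\|\big(f(X\cup\{y\})-f(X)\big)\one_{\{y\sim X\}}\big\|_{3/2}.
\]

\begin{lemma}\label{hardy}
For small $z$ we have $z\int\varrho(y)^2\jb y^{-2}dy\le C\cE(f)$.
\end{lemma}

\begin{proof}
\textbf{Step 1. A cavity around $y$.}
Choose a smooth $\theta:[0,\infty)\to[0,1]$ with $\theta=1$ on $[0,3]$, $\theta=0$ on $[15,\infty)$, and $|\theta'|\le1/10$. Let $d=\dist(y,X)>0$. At most one $40$-cluster $S$ has a center within distance $15$ of $y$. Let $n=\#S$, with $n=0$ if there is none. By \eqref{tree}, any fixed exponential moment of $n$ is bounded, uniformly in $y$, when $z$ is small enough. For $0\le s\le1$, define $X_y^s$ by moving each $x\in S$ to
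\[
x+s^2\theta(d)\Big(3+\frac{|x-y|}{40n}\Big)\frac{x-y}{|x-y|}.
\]
The tagged sphere may be among those moved. The displacements are at most $4$. The map $x\mapsto x/|x|$ is monotone, so distances within $S$ are multiplied by at least $1+s^2\theta(d)/(40n)$.

We only use the cases in which $s=1$ or $y\sim X$. Let $I_s$ be the indicator that one of these holds. In both cases $X_y^s\cup\{y\}$ is a packing, and $h_i\ge s^2\theta(d)/(20n)$ for the moved spheres. If $s=1$, the gaps around $y$ are at least $1$.

\smallskip\noindent\textbf{Step 2. Change of variables.}
Put $J=1+d^{-2}$. We claim that there is $C_1$ such that, for every translation invariant $H\ge0$,
\begin{equation}\label{cv}
\int\E_0\big[C_1^{-n}I_sJ\,H(y,X_y^s)\big]dy\le C\int\E_0\big[H(y,X)\one_{\{y\sim X\}}\big]dy .
\end{equation}
By stationarity we may fix $y$ and integrate over the tagged center instead. For each $n$, use \eqref{GNZ} to integrate over the centers of $S$ with Lebesgue measure. The nearest center to $y$ remains the nearest. It is moved by a radial map with radial derivative at least $1/2$, whose tangential stretch is at least $1$, and at least $3/d$ if $s=1$ and $d\le3$. Given this center, the others are moved by expanding radial maps. The full map is therefore injective with Jacobian at least $cJ$.

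After changing variables and using \eqref{GNZ} again, we get a sum over the possible images of $S$ in the new packing. An image is a set of $n$ centers, connected by steps of length at most $48$, with a center within distance $19$ of $y$. A packing contains at most $C^n$ such sets. Choosing $C_1$ large and summing over $n$ proves \eqref{cv}.

\smallskip\noindent\textbf{Step 3. Transport to infinity.}
We take
\[
H(y,X)=\sum_{x_i\in X\cup\{y\}}e^{-|x_i-y|}\,h_i\,|\nabla_if(X\cup\{y\})|^2 .
\]
By \eqref{GNZ} and \eqref{two}, the right side of \eqref{cv} is at most $C\cE(f)/z$. Let $G_s(y)=f(X_y^s\cup\{y\})$. Under variations of $s$, the moved spheres have speed at most $8s\theta(d)$. Under variations of $y$, they have speed at most $C(\theta(d)J)^{1/2}$, because $\theta'^2\le C\theta$. They lie within distance $Cn$ of $y$. By the bounds on the gaps in Step 1,
\[
I_s|\partial_sG_s|^2\le C^{n+1}I_sH(y,X_y^s),\qquad|\nabla_yG_1|^2\le C^{n+1}JH(y,X_y^1).
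\]
H\"older's inequality with exponents $6$ and $2$, the exponential moments of $n$, and \eqref{cv} show that
\[
k(y):=\big\|(G_1(y)-G_0(y))\one_{\{y\sim X\}}\big\|_{3/2}+\|\nabla_yG_1(y)\|_{3/2}\quad\text{satisfies}\quad z\int k^2\le C\cE(f).
\]
Since $f$ is local and bounded, $\|G_1(y)-f(X)\|_{3/2}\to0$ as $|y|\to\infty$. A fixed ray from $y\ne0$, directed away from the origin, almost surely contains no center. Hence
\[
\varrho(y)\le k(y)+\int_{|y|}^\infty k(ty/|y|)\,dt .
\]
The one-dimensional Hardy inequality $\int_0^\infty(\int_s^\infty k)^2ds\le4\int_0^\infty k^2t^2dt$ completes the proof.
\end{proof}

\subsection{A covariance inequality}
For $q\in\Z^3$, let $Q_q=q+[0,1)^3$ and
\[
\varrho_q=\|\varrho\|_{L^2(Q_q)},\qquad\omega_q=\sum_{q'}e^{-|q-q'|}\varrho_{q'} .
\]
By Lemma \ref{hardy},
\begin{equation}\label{omega}
z\sum_q\jb q^{-2}\omega_q^2\le C\cE(f).
\end{equation}

\begin{lemma}\label{cov}
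For small $z$, if $g$ depends only on $Y_B$, where $B=B_\ell(q)$, then
\[
|\E_0[g(f-\E_0f)]|\le C_\ell\,z^{2/3}\|g\|_3\,\omega_q .
\]
\end{lemma}

\begin{proof}
Let $\delta_q$ be the supremum of $e^{-z|A|}|\E_Af-\E_{A'}f|$ over $B_2\subset A\subset A'\subset A\cup Q_q$. Decompose according to the lexicographically first center $y$ in $A'\setminus A$, and use \eqref{GNZ}:
\[
\E_Af-\E_{A'}f=z\int_{A'\setminus A}\PP_A(Y_{A_y}=\emptyset)\big(\E_{A_y}f(X\cup\{y\})-\E_{A'}f\big)dy .
\]
Here $A_y=A\cup B_2(y)\cup\{y'\in A':y'<y\}$. By \eqref{del}, replacing $\E_{A_y}f(X\cup\{y\})$ by $\E_{A_y}f$ costs at most $e^{z|A_y|}\varrho(y)$. The sets $A_y$ and $A'$ are both obtained from $A$ by additions in a bounded number of cubes near $q$. Hence
\[
\delta_q\le Cz\varrho_q+Cz\sum_{|q'-q|\le C}\delta_{q'} .
\]
As $\delta_q\le2\|f\|_\infty$, iteration gives $\delta_q\le Cz\omega_q$ for small $z$.

Let $\tilde f(Y)=f(Y\setminus Y_B)$. Given $Y_B$, the law of $Y\setminus Y_B$ is $\PP_A$ with $A=B_2\cup B\cup\bigcup_{y\in Y_B}B_2(y)$. Therefore
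\[
|\E_0[g(\tilde f-\E_0f)]|\le C_\ell\,z\|g\|_1\omega_q .
\]
Next, remove the at most $C_\ell$ centers of $Y_B$ one at a time in lexicographic order. By \eqref{GNZ} and \eqref{del}, $\E_0|f-\tilde f|^{3/2}\le C_\ell z\int_B\varrho^{3/2}$. So $\|f-\tilde f\|_{3/2}\le C_\ell z^{2/3}\omega_q$, and H\"older's inequality finishes the proof.
\end{proof}

\section{Estimates for the auxiliary flow}\label{sec5}

Fix a unit vector $\xi$. The flow of one sphere under the force $\xi$ is
\[
U=D_0\curl\big(\psi(|x|)\,\xi\times x\big),\qquad\psi(r)=\tfrac12\ \ (r\le1),\qquad\psi(r)=\tfrac3{4r}-\tfrac1{4r^3}\ \ (r\ge1).
\]
Let $\mathcal H$ be the completion of the compactly supported divergence-free fields under $\|\cdot\|$, with inner product $(\cdot,\cdot)$. If $u\in\mathcal H$ is rigid on $B_1$, then $(U,u)=\xi\cdot v_0$. Since $\|U\|^2=D_0$,
\begin{equation}\label{square}
2\xi\cdot v_0-\|u\|^2=D_0-\|u-U\|^2 .
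\end{equation}

We need an operator which localizes a divergence-free field $W$ to a finite set $S$ of spheres. Let $\bar x$ be the barycenter of $S$. Let $\zeta\in C_c^\infty(B_{3/2})$ equal $1$ on $B_1$, and put $\chi_S=1-\prod_{x_i\in S}(1-\zeta(\cdot-x_i))$. Define
\[
\cR_SW=\curl(\chi_SA),\qquad A(x)=\int_0^1tW(\bar x+t(x-\bar x))\times(x-\bar x)\,dt .
\]
Since $\curl A=W$, the field $\cR_SW$ equals $W$ on the spheres of $S$. It is supported in $S+B_{3/2}$. If $S$ is a $t$-cluster with $t\le4$, then
\begin{equation}\label{R}
\|\cR_SW\|^2\le C(\#S)^3\|W\|^2_{W^{1,\infty}(\operatorname{conv}S+B_2)} .
\end{equation}

\subsection{Two spheres}
Let $\mathcal H_x$ be the closure of $\cA(\{0,x\})$ in $\mathcal H$. The following lemma is the dual form of \eqref{beta}.

\begin{lemma}\label{dual}
We have $0<\beta<\infty$. For every $\eta>0$ there are $R\ge8$ and a measurable family $w_x$, $|x|>2$, with $U+w_x\in\mathcal H_x$ and the following properties.

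\textup{(i)} $\int\|w_x\|^2dx\le\beta+\eta$.

\textup{(ii)} The translational velocities $v_0(x)$ and $v_1(x)$ of $U+w_x$ are smooth and coincide for $|x|$ near $2$, and $\nabla_x\cdot(v_1-v_0)=0$.

\textup{(iii)} If $|x|\ge R$, then $w_x=\cR_{\{x\}}(U(x)-U)$. For $|x|\le R$, the $w_x$ are bounded in $\mathcal H$ and supported in $B_{R+2}$.
\end{lemma}

\begin{proof}
By modifying $\psi$, we get a smooth divergence-free $\tilde U$ which equals $D_0\xi$ in $B_5$ and $U$ outside $B_6$. Define
\[
u_x^0=\tilde U+\cR_{\{x\}}(\tilde U(x)-\tilde U)\quad(|x|<8),\qquad u_x^0=U+\cR_{\{x\}}(U(x)-U)\quad(|x|\ge8).
\]
This family has $v_0=D_0\xi$ and $v_1=\tilde U(x)$. It satisfies (ii) and (iii), and $\|u_x^0-U\|^2\le C|x|^{-4}$.

Let $\mathcal N$ consist of the bounded measurable families $n_x\in\mathcal H_x$ which vanish for $x$ outside a compact subset of $\{|x|>2\}$, are supported in a fixed ball, and satisfy (ii). Every $u^0+n-U$ with $n\in\mathcal N$ satisfies (ii) and (iii) for some $R$. Let $u^*$ minimize $\int\|u_x-U\|^2dx$ over the closure of $u^0+\mathcal N$ in the $L^2(dx;\mathcal H)$ distance. It suffices to prove that this minimum equals $\beta$. The minimum is finite, and it is positive because $U\notin\mathcal H_x$.

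Let $U_x\in\mathcal H_x$ be the flow driven by the forces $(\xi,0)$; it is the orthogonal projection of $U$. Let $g_x^\chi\in\mathcal H_x$ be the flow driven by $(-\nabla\chi(x),\nabla\chi(x))$. Then $\Gamma_x(\xi-\nabla\chi,\nabla\chi)=\|U_x+g_x^\chi\|^2$. For $u\in\mathcal H_x$, \eqref{square} gives
\[
D_0-\|U_x+g_x^\chi\|^2=\|u-U\|^2-\|U_x+g_x^\chi-u\|^2-2\nabla\chi\cdot(v_1-v_0).
\]
For $\chi\in C_c^\infty(\R^3)$, the last term integrates to zero on $u^0+\mathcal N$ by (ii), and hence also on $u^*$. So it remains to show that $g:=u^*-U_x$ is a limit of fields $g^\chi$.

By minimality, $g$ is orthogonal to $\mathcal N$. Testing with families for which $v_0=v_1=0$, we find that $(g_x,u)=F_0(x)\cdot v_0+F_1(x)\cdot v_1$ for $u\in\mathcal H_x$, with $F_0,F_1\in L^2_{\rm loc}$. Testing with $v_0=v_1$ gives $F_0=-F_1$. Testing with $v_0=0$ and divergence-free $v_1$ gives $F_1=\nabla\chi$ for some $\chi\in H^1_{\rm loc}(\{|x|>2\})$. Thus $g=g^\chi$ and $\int\Gamma_x(-\nabla\chi,\nabla\chi)dx<\infty$.

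We approximate $\chi$ in this norm. By \eqref{two}, the norm is equivalent to the Dirichlet norm away from $|x|=2$. After subtracting a constant, Hardy's inequality lets us cut $\chi$ off at infinity. We may then truncate its values. Choose smooth functions $\psi_k$ such that
\begin{equation}\label{log}
0\le\psi_k\le1,\quad\psi_k=1\text{ near }0,\quad\psi_k=0\text{ on }[1/k,\infty),\quad\int_0^1h\,\psi_k'(h)^2dh\to0 .
\end{equation}
They exist because $\int_0^1dh/h=\infty$. Since $\Gamma(h_{01})\le Ch_{01}$, the functions $(1-\psi_k(|x|-2))\chi$ converge to $\chi$. Mollifying them completes the proof.
\end{proof}

\subsection{Infinitely many spheres}
Fix $\eta$, and take $R$ and $w_x$ from Lemma \ref{dual}. In this subsection the constants, and the required smallness of $z$, depend on $\eta$.

\begin{prop}\label{flow}
For small $z$ there is a random field $u\in\cA(X)$ such that
\begin{gather}
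\E_0\|u-U\|^2\le(\beta+\eta)z+Cz^{13/12},\label{energy}\\
|\E_0\,\partial_uf|\le Cz^{7/12}\cE(f)^{1/2}\quad\text{for all }f\in\cC_0\text{ depending only on the centers}.\label{error}
\end{gather}
\end{prop}

\begin{proof}
Put $L=z^{-7/6}$. By cutting off $\psi$, we get a divergence-free $U_L$ which equals $U$ in $B_L$ and vanishes outside $B_{2L}$. It satisfies $\|U-U_L\|^2\le C/L$, and $|\nabla^kU_L|\le C_k|x|^{-1-k}$ outside $B_1$. We construct $u=u^1+u^2+u^3$.

\smallskip\noindent\textbf{Step 1. Moving close spheres together.}
For a set $S$ of centers, let $c_S$ be the mean of $U_L$ over $S$ if $\#S\le6$, and let $c_S=0$ otherwise. Fix a probability density $\gamma\in C_c^\infty((3,4))$, and set
\[
u^1=U_L+\int\sum_S\cR_S(c_S-U_L)\,\gamma(t)\,dt .
\]
The sum runs over the $t$-clusters $S\ne\{0\}$ which meet $B_{3L}$. Each $\cR_S$ vanishes on the spheres outside $S$. So $u^1\in\cA(X)$, and its translational velocities are
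\[
v_i=\int c_{S_t(i)}\,\gamma(t)\,dt,
\]
where $S_t(i)$ is the $t$-cluster of $x_i$. In particular $v_i=v_j$ when $|x_i-x_j|<3$.

The velocity $v_i$ depends only on the centers within distance $24$ of $x_i$. If these move by $\epsilon$, then $c_{S_t(i)}$ is given by the same formula for all $t$ outside a set of measure $C\epsilon$. Hence $v_i$ is Lipschitz in the centers, with constant $C\jb{x_i}^{-1}$. The constant improves to $C\jb{x_i}^{-2}$ where the $4$-cluster of $x_i$ has at most six centers, since then only the oscillation of $U_L$ enters.

\smallskip\noindent\textbf{Step 2. Correcting pairs.}
Consider an isolated pair $i,j\ge1$. Write $x=x_i-x_j$ and $\bar x=(x_i+x_j)/2$, and put
\[
\pi(x)=\int_{|x|}^\infty\gamma,\qquad W(x)=U_L(\bar x+x/2)-U_L(\bar x-x/2).
\]
Then $v_i=U_L(x_i)-\frac12\pi W$ and $v_j=U_L(x_j)+\frac12\pi W$, so
\[
\nabla_i\cdot v_i+\nabla_j\cdot v_j=-\nabla\pi\cdot W .
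\]
For fixed $\bar x$, the field $W$ is divergence free and odd. Let $A(x)=\int_0^1tW(tx)\times x\,dt$ and $k_{ij}=\frac12A\times\nabla\pi$. Then $k_{ji}=-k_{ij}$ and
\[
\nabla_i\cdot k_{ij}+\nabla_j\cdot k_{ji}=\nabla_x\cdot(A\times\nabla\pi)=\nabla\pi\cdot W .
\]
Let $\vartheta$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. We set
\[
u^2=\sum_{i\ne j,\ i,j\ge1}\ \prod_{l\ne i,j}\vartheta\big(|x_l-\bar x|/10\big)\ \cR_{\{x_i\}}k_{ij},
\]
where the product includes $l=0$. A term is nonzero only if $x_j$ is at distance between $3$ and $4$ from $x_i$ and all other centers are at distance at least $8$ from $x_i$. So $u^2\in\cA(X)$. Its velocities and their gradients are bounded by $C\jb{x_i}^{-2}$.

\smallskip\noindent\textbf{Step 3. Correcting near the tagged sphere.}
Let $u_x^1$ be the field of Step 1 for the packing $\{0,x\}$. Put $d_x=U_L+w_x-u_x^1$ for $|x|\le R$, and $d_x=0$ otherwise. This field is supported in $B_{R+2}$, and for large $L$ it does not depend on $L$. By Lemma \ref{dual}, its two translational velocities are Lipschitz in $x$ and coincide for $|x|$ near $2$. We set
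\[
u^3=\sum_{i\ge1}\ \prod_{l\ne0,i}\vartheta\big(|x_l|/(2R)\big)\ d_{x_i}\in\cA(X).
\]

\smallskip\noindent\textbf{Step 4. The energy.}
Put $\ell=5R$. The field $u-U_L$ is a sum, over the $\ell$-clusters $S$, of fields $w^S$ with disjoint supports. If $S=\{0\}$, then $w^S=0$. If $S=\{x\}$ or $S=\{0,x\}$, then $w^S=w_x$ for $|x|\le L-2$, and $\|w^S\|^2\le C|x|^{-4}$ for larger $|x|$. The intensity of $Y$ is at most $z$, so these clusters contribute at most $(\beta+\eta)z+Cz/L$ to the mean energy.

Every other cluster contains at least two centers of $Y$. By \eqref{R}, for any $x\in S$,
\[
\|w^S\|^2\le C(\#S)^C\big(\jb x^{-4}+\jb x^{-2}\one_{\{\#S\ge7\}}\big),
\]
and $w^S=0$ unless $S$ meets $B_{3L}$. By \eqref{tree}, these clusters contribute at most $C(z^2+z^6L)$. Since $\|U-U_L\|\le Cz^{7/12}$, the triangle inequality gives \eqref{energy}.

\smallskip\noindent\textbf{Step 5. The divergence.}
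From now on $v_i$ denotes the translational velocity of the full field $u$. We regard it as a translation invariant function of $(x_0,x_1,\dots)$. These functions are Lipschitz, vanish for $|x_i-x_0|>3L$, and satisfy $v_i=v_j$ whenever $h_{ij}$ is small. So we may integrate by parts in each large fibre without boundary terms. We first multiply $f$ by a function $\varphi(x_0)\in C_c^\infty$ of integral one. The term containing $\nabla\varphi$ vanishes by stationarity, and we obtain
\[
\E_0\,\partial_uf=-\E_0[fg],\qquad g=\sum_{i\ge0}\nabla_i\cdot v_i .
\]
Taking $f=1$ shows that $\E_0g=0$.

An $\ell$-cluster with at most two centers contributes nothing to $g$. For a single center this holds because $v_i=U_L(x_i)$ or $v_0=D_0\xi$. For two centers of $Y$ it follows from Step 2, and for $\{0,x\}$ it follows from Lemma \ref{dual}(ii). Hence $g=\sum_qg_q$, where $g_q$ is the sum of $\nabla_i\cdot v_i$ over those $x_i\in Q_q$ whose $\ell$-cluster has at least three centers.

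The function $g_q$ depends only on $Y_{B_{3\ell}(q)}$ and vanishes for $|q|>4L$. Let $N_q=\#Y_{B_{3\ell}(q)}$. By Steps 1--3,
\[
|g_q|\le\begin{cases}C\one_{\{N_q\ge2\}},&|q|\le3\ell,\\
C\jb q^{-2}\one_{\{N_q\ge3\}}+C\jb q^{-1}\one_{\{N_q\ge7\}},&|q|>3\ell .\end{cases}
\]
Since $\PP_0(N_q\ge k)\le(Cz)^k$,
\[
\sum_q\jb q^2\|g_q\|_3^2\le C\big(z^{4/3}+z^2L+z^{14/3}L^3\big)\le Cz^{5/6}.
\]
Lemma \ref{cov} and \eqref{omega} now give
\[
|\E_0[fg]|\le Cz^{2/3}\sum_q\|g_q\|_3\,\omega_q\le Cz^{2/3}z^{5/12}z^{-1/2}\cE(f)^{1/2},
\]
which is \eqref{error}.
\end{proof}

\section{Proofs of the main theorems}\label{sec6}

\subsection{Arbitrary concentration}

\begin{proof}[Proof of Theorem \ref{main1}]
Part (i) was proved in Section \ref{sec2}. Part (iii) follows from Propositions \ref{clt}, \ref{pos} and \ref{erg}.

For (ii), fix $R$ and a nonnegative $\zeta\in C_c^\infty(\R^3)$ which equals $1$ on $B_R$. With $\psi_k$ as in \eqref{log}, let
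\[
f_k=\sum_{i\ne j}\zeta(x_i-x_0)\,\psi_k(h_{ij})\in\cC .
\]
The open set $\{f_k>1/2\}$ contains every state in which a particle with $|x_i-x_0|<R$ touches another one. The sum has at most $C_R$ nonzero terms. So \eqref{two} gives
\[
f_k^2+\Gamma(f_k)\le C_R\sum_{i\ne j,\ x_i-x_0\in\operatorname{supp}\zeta}\big(\psi_k(h_{ij})^2+h_{ij}\psi_k'(h_{ij})^2\big).
\]
For fixed orientations, $h_{ij}$ is the distance from $x_j-x_i$ to a convex body of bounded diameter. By \eqref{GNZ} and the coarea formula,
\[
\int f_k^2\,dm+\cE(f_k)\le C_{R,z}\int_0^1\big(\psi_k^2+h\psi_k'^2\big)dh\longrightarrow0 .
\]
Thus the set of states with a contact has zero capacity. The process started from $m$ almost surely never visits such a set \cite[Theorem 4.2.1]{FOT}.
\end{proof}

\subsection{Dilute suspensions}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $|\xi|=1$ and $\Delta=D_0-\xi\cdot D\xi$. By \eqref{GNZ} and \eqref{del}, $\phi=\frac{4\pi}3z(1+O(z))$. So we must show that $\Delta/z\to\beta$.

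For the lower bound, take $\chi\in C_c^\infty(B_R)$ and use $f=\sum_{i\ge1}\chi(x_i-x_0)$ in \eqref{D}. Discarding the spheres with centers outside $B_R$ enlarges $\cA(X)$, and so increases $\Gamma$. Under $\PP_0$, the probability density of finding exactly one center in $B_R$, at the point $x$, is $z(1+O_R(z))$. The probability of two or more centers is $O_R(z^2)$. Since $\Gamma(\xi\cdot x_0+f)$ is bounded,
\[
\Delta\ge z\int_{2<|x|<R}\Big(D_0-\Gamma_x(\xi-\nabla\chi,\nabla\chi)\Big)dx-O_{R,\chi}(z^2).
\]
The integrand is nonnegative outside the support of $\chi$. Letting $z\to0$, then $R\to\infty$, and then optimizing in $\chi$, we get $\liminf\Delta/z\ge\beta$.

For the upper bound, insert the field of Proposition \ref{flow} in \eqref{Gamma}. By \eqref{square}, for $f\in\cC_0$ depending only on the centers,
\begin{align*}
\cE(\xi\cdot x_0+f)&\ge D_0-\E_0\|u-U\|^2+2\E_0\,\partial_uf\\
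&\ge D_0-(\beta+\eta)z-Cz^{13/12}-Cz^{7/12}\cE(f)^{1/2}.
\end{align*}
Along a minimizing sequence in \eqref{D}, the Pythagorean theorem gives $\cE(f)\to\cE(\xi\cdot x_0)-\xi\cdot D\xi\le\Delta$. Hence
\[
\Delta\le(\beta+\eta)z+Cz^{13/12}+Cz^{7/12}\Delta^{1/2}.
\]
This implies $\limsup\Delta/z\le\beta+\eta$, and $\eta>0$ is arbitrary.
\end{proof}

\appendix
\section{Proof of Proposition \ref{clt}}

We follow the resolvent method of \cite{KV}. In this appendix, $\E$ refers to the process started from $m$, $P_t$ is its semigroup, and $(\cdot,\cdot)$ is the inner product of $L^2(m)$. We use quasi-continuous versions of functions in $\cF$, and write $\Delta_tf=f(Z_t)-f(Z_0)$. The Lyons--Zheng decomposition \cite[Section 5.7]{FOT} and the Burkholder--Davis--Gundy inequality give
\begin{equation}\label{LZ}
\E\sup_{t\le T}|\Delta_tf|^2\le CT\cE(f)\quad(f\in\cF),\qquad\E|\Delta_tf|^p\le C_{f,p}\,t^{p/2}\quad(f\in\cC,\ p\ge2).
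\end{equation}
Let $\xi$ be a coordinate vector and $A_t=\xi\cdot(x_0(t)-x_0(0))$. Put $\mathsf c=\cos(2\pi\xi\cdot x_0)$ and $\mathsf s=\sin(2\pi\xi\cdot x_0)$, which belong to $\cC$.

\smallskip\noindent\textbf{Step 1. Short times.}
By \eqref{LZ} and Kolmogorov's criterion, the $C^{1/3}([0,1])$ norm $H$ of $(\mathsf c,\mathsf s)(Z_t)$ has all moments. On time intervals of length at most $H^{-3}$, the increments of $A$ are comparable to those of $(\mathsf c,\mathsf s)$. Hence $\sup_{t\le1}|A_t|\le C(1+H^3)$, and $\E A_t^4\le Ct^2$ for $t\le1$.

For $\varphi,f,g\in\cC$ we have $t^{-1}\E[\varphi(Z_0)\Delta_tf]\to-\cE(\varphi,f)$ as $t\to0$. The product rule then gives $(2t)^{-1}\E[\varphi(Z_0)\Delta_tf\,\Delta_tg]\to\int\varphi\,\Gamma(f,g)\,dm$. Since
\[
2\pi A_t=\mathsf c(Z_0)\Delta_t\mathsf s-\mathsf s(Z_0)\Delta_t\mathsf c+O(A_t^2),
\]
it follows that
\begin{equation}\label{short}
\lim_{t\to0}\frac1{2t}\E(A_t+\Delta_tg)^2=\cE(\xi\cdot x_0+g).
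\end{equation}
This holds first for $g\in\cC$, and then for $g\in\cF$ by \eqref{LZ}.

\smallskip\noindent\textbf{Step 2. A martingale.}
Let $b_t=\E[A_t\mid Z_0]$. By reversibility, $(b_t,g)=-\frac12\E[A_t\Delta_tg]$. So \eqref{short} gives $(b_t,g)/t\to-\cE(\xi\cdot x_0,g)$ for $g\in\cF$. Since $b_{t+s}=b_t+P_tb_s$, we obtain
\[
(b_t,g)=-\int_0^t\cE(\xi\cdot x_0,P_sg)\,ds .
\]
For $\lambda>0$, let $f_\lambda\in\cF$ minimize $\cE(\xi\cdot x_0+f)+\lambda(f,f)$. It is translation invariant by uniqueness. Its Euler--Lagrange equation turns the last identity into $b_t+P_tf_\lambda-f_\lambda=\lambda\int_0^tP_sf_\lambda\,ds$. Therefore
\[
M_t^\lambda=A_t+\Delta_tf_\lambda-\lambda\int_0^tf_\lambda(Z_s)\,ds
\]
is a martingale with stationary increments. Its variance is linear in $t$, so \eqref{short} gives $\E(M_t^\lambda)^2=2t\,\cE(\xi\cdot x_0+f_\lambda)$. In the same way, $\E(M_t^\lambda-M_t^{\lambda'})^2=2t\,\cE(f_\lambda-f_{\lambda'})$.

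As $\lambda\to0$, the minimum tends to $\xi\cdot D\xi$. Hence $\lambda(f_\lambda,f_\lambda)\to0$, and $f_\lambda$ is Cauchy for $\cE$. So $M^\lambda$ converges to a martingale $M^0$ of variance $2t\,\xi\cdot D\xi$. Take $\lambda=1/T$. Approximate $f_\lambda$ in $\cE$, uniformly for small $\lambda$, by a fixed element of $\cC$, which is bounded. Then \eqref{LZ} and Doob's inequality give
\begin{equation}\label{approx}
\E\sup_{t\le T}|A_t-M_t^0|^2=o(T).
\end{equation}
All of these objects are linear in $\xi$, so the conclusions hold for every $\xi\in\R^3$.

\smallskip\noindent\textbf{Step 3. Conclusion.}
The martingale $M^0$ depends only on the path of $Z$ modulo translations. By the Markov property and the spectral theorem, an event of this kind which is invariant under the unit time shift has the form $\{Z_0\in I\}$ with $\cE(\one_I)=0$. Translations preserve $m$ and $\cE$, and hence the law of $Z$. So $\one_I$ is translation invariant, and it is constant by hypothesis. The increments of $M^0$ are thus stationary and ergodic. The martingale invariance principle \cite[Theorem 18.3]{Bi} and \eqref{approx} complete the proof. \qed

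\end{document}
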